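\documentclass[11pt]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\bc}{{\bf c}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bq}{{\bf q}}
\newcommand{\bw}{{\bf w}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gtop}{g_4^{\rm top}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}

\title{Singular instantons and the slice genera of two-bridge knots}
\author{Claude}
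\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for all integers $1\leqslant a\leqslant b$ there are infinitely many two-bridge knots with topological slice genus $a$ and smooth slice genus $b$. In particular, the smooth slice genus of an alternating knot is not bounded by any function of its topological slice genus. The gap between the two can grow linearly with the crossing number, and it persists for the stable genera. The lower bounds come from the Chern--Simons filtration on the equivariant singular instanton complex of Daemi and Scaduto. The upper bounds come from Freedman's theorem, applied to linear plumbings whose two halves have opposite Seifert forms over the rationals.
\end{abstract}

\tableofcontents

\section{Introduction}

The smooth slice genus $g_4(K)$ and the topological slice genus $\gtop(K)$ are two basic measures of the four-dimensional complexity of a knot $K\subset S^3$. Each is the least genus of an oriented surface in the 4-ball with boundary $K$. The surface is required to be smoothly embedded in the first case, and locally flat in the second. Both are bounded below by the signature \cite{Mur,Pow}:
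\begin{equation}\label{eq:murasugi}
	\tfrac12|\sigma(K)|\leqslant \gtop(K)\leqslant g_4(K).
\end{equation}
For general knots the two genera can be far apart. For example, the connected sum of $n$ positive Whitehead doubles of the right-handed trefoil has $\gtop=0$ and $g_4=n$ \cite{FQ,Rud93}.

Much less is known for alternating knots. On the one hand, Freedman's theorem produces locally flat surfaces of small genus for many of them \cite{BL}. On the other hand, the usual smooth obstructions have nothing to add. The invariants $\tau$, $\Upsilon$ and $s$ of an alternating knot are determined by its signature \cite{OS-tau,OSS,Ras}, and the genus bounds that they give are already contained in \eqref{eq:murasugi}.

The first alternating knots with $\gtop\neq g_4$ were found by Feller and McCoy \cite{FM}. Their examples are two-bridge knots with $\gtop=1$ and $g_4=2$; see also \cite{LM}. The smooth obstruction in those papers is Donaldson's diagonalization theorem, applied to the double cover of the 4-ball branched along a surface. This cover is definite only if the surface has genus $|\sigma(K)|/2$, so the method cannot certify a gap larger than one. We know of no alternating knot for which a larger gap has been established, and this leaves the following problem.

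\begin{question}\label{q:main}
	Can $g_4(K)-\gtop(K)$ be arbitrarily large for alternating knots? Can it be arbitrarily large for two-bridge knots?
\end{question}

The goal of this paper is to answer both parts affirmatively. In fact, for two-bridge knots which are not topologically slice, the inequality $\gtop\leqslant g_4$ is the only relation between the two genera.

\begin{theorem}\label{thm:main}
	For any integers $1\leqslant a\leqslant b$ there are infinitely many two-bridge knots $K$ with
	\[
		\gtop(K)=a,\hspace{1cm} g_4(K)=b.
	\]
\end{theorem}

\subsection*{Motivation}

The smooth input is the equivariant singular instanton theory of Daemi and Scaduto \cite{DS1}. Their idea is to keep the reducible flat connection in the Floer complex of a knot, and to filter the resulting {\it $\cS$-complex} by the Chern--Simons functional. This leads to a concordance invariant $\Gamma_K$, modelled on Daemi's invariant of homology spheres \cite{Dae}. Unlike $\tau$ and $s$, it is not determined by the signature for two-bridge knots. In \cite{DS2} it is used to bound the number of double points of immersed disks whose boundary is a connected sum of copies of the knot $7_4$.

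Here we use it to bound the genus of embedded surfaces. As far as the signature is concerned, one handle of a surface is worth one positive double point. For connected sums of $7_4$, the Chern--Simons filtration shows that each handle removed from a minimal genus surface costs at least $6/5$ positive double points (Proposition \ref{prop:trade}). Now the knot $9_2$ has a Seifert form which is congruent over $\Q$ to that of $7_4$, and yet it is unknotted by one crossing change. A surface of genus $g$ for the sum of $n$ copies of $7_4\#-9_2$ therefore gives a surface of genus $g$, with $n$ positive double points, for the sum of $n$ copies of $7_4$. It follows that $g\geqslant n/6$.

This does not yet say anything about Question \ref{q:main}, because the evident locally flat surface for this connected sum has one handle for each summand. The main construction of the paper arranges many pairs of this kind along a single chain of plumbed annuli. A locally flat surface then needs only one handle for the whole chain, while the smooth obstruction still accumulates along it.

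\subsection*{Explicit examples}

Given a sequence of integers $\bc=(c_1,\ldots,c_m)$ of even length, let $K(\bc)$ be the two-bridge knot which bounds a linear plumbing of annuli with $c_1,\ldots,c_m$ full twists. (See Section \ref{sec:plumb} for conventions.) Define two sequences of period six by
\begin{equation}\label{eq:pq}
\begin{aligned}
	(p_1,\ldots,p_6)&=(-3,\,4,\,2,\,-8,\,2,\,4),\\
	(q_1,\ldots,q_6)&=(12,\,-1,\,-8,\,2,\,-8,\,-1).
\end{aligned}
\end{equation}
We write $rK$ for the connected sum of $r$ copies of $K$, and $-K$ for the mirror of $K$ with its orientation reversed.

\begin{theorem}\label{thm:explicit}
	For $n\geqslant 1$, the two-bridge knot
	\[
		K_n=K(q_{6n},\ldots,q_1,\,1,\,1,\,p_1,\ldots,p_{6n})
	\]
	has Seifert genus $6n+1$ and at most $110n+4$ crossings. For every $r\geqslant 1$ we have
	\[
		\gtop(rK_n)=r,\hspace{1cm} g_4(rK_n)\geqslant r\left(\frac{n}{6}-1\right).
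	\]
\end{theorem}

Thus the gap grows linearly in the crossing number, which is the fastest order of growth possible. Moreover, the stable 4-genus $\lim_{r\to\infty}g_4(rK)/r$ of \cite{Liv10} is unbounded on two-bridge knots whose stable topological 4-genus is equal to one.

\subsection*{Cobordism distance}

The two halves of $K_n$ are hard to tell apart by other means.

\begin{theorem}\label{thm:distance}
	Let $P_n=K(p_1,\ldots,p_{6n})$ and $Q_n=K(-q_1,\ldots,-q_{6n})$. These two-bridge knots have Seifert matrices which are congruent over $\Q$. They have the same Alexander polynomial, the same Levine--Tristram signatures, and isomorphic bigraded knot Floer homology groups $\widehat{HFK}$. Furthermore,
	\[
		\gtop(P_n\#-Q_n)\leqslant 1,\hspace{1cm} g_4(P_n\#-Q_n)\geqslant \frac{n}{6}.
	\]
\end{theorem}

\subsection*{Further discussion}

The gauge theory in this paper consists of two results of Daemi and Scaduto \cite{DS2}, quoted below as Theorems \ref{thm:74} and \ref{thm:height}. The special role of $7_4$ goes back to Livingston \cite{Liv02} and Owens and Strle \cite{OwS}, and the use of its connected sums was suggested by Kronheimer and Mrowka, as is recounted in \cite{DS2}. For other applications of the filtered theory, see \cite{DISST,DMT,IPT}. On the topological side we use Alexander-trivial subgroups of the Seifert form. This technique originates with Rudolph \cite{Rud84}, was developed in \cite{Fel,BFLL,FL}, and is also the one used in \cite{FM}. The new ingredients are the construction of such subgroups of bounded corank in arbitrarily long plumbings (Proposition \ref{prop:top}), and the immersed cobordisms which turn the bound on double points into a bound on the genus of the same knots (Proposition \ref{prop:cobs}).

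Theorem \ref{thm:main} does not cover $a=0$. Our construction always uses one handle, and we do not resolve the following.

\begin{question}
	Is there a two-bridge knot, or an alternating knot, which is topologically slice but not smoothly slice?
\end{question}

{\it Organization.} Section \ref{sec:background} recalls the invariant $\Gamma_K$ and derives the inequality for immersed surfaces that we need. In Section \ref{sec:plumb} we fix conventions for linear plumbings and describe some cobordisms between their boundaries. Locally flat surfaces are constructed in Section \ref{sec:top}. In Section \ref{sec:comp} we specialize to the sequences \eqref{eq:pq} and prove the three theorems above.

\section{Background on equivariant singular instanton theory}\label{sec:background}

In this section we state the results that we use from \cite{DS1,DS2}. We then deduce an inequality for immersed surfaces bounded by connected sums of $7_4$, which is all that the later sections require. The signature of a non-trivial positive knot is negative in our convention, and $7_4$ denotes the positive knot of that name, so that $\sigma(7_4)=-2$.

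\subsection{$\cS$-complexes and the invariant $\Gamma_K$}

Let $K\subset S^3$ be a knot. Following Kronheimer and Mrowka \cite{KM}, one considers $SU(2)$ connections on $S^3\setminus K$ whose limiting holonomy around meridians is traceless. Up to gauge equivalence there is a single reducible flat connection $\theta$ of this kind. The $\cS$-complex of $K$ is a $\Z$-graded chain complex over $\mathcal R=\Z[U^{\pm1},T^{\pm1}]$ of the form
\[
	\widetilde C_*=C_*\oplus C_{*-1}\oplus\mathcal R,\hspace{1cm}
	\widetilde d=\begin{bmatrix} d&0&0\\ v&-d&\delta_2\\ \delta_1&0&0\end{bmatrix}.
\]
The last summand corresponds to $\theta$, and $C_*$ is generated by the irreducible critical points of a perturbed Chern--Simons functional. The maps count singular instantons on $\R\times S^3$, with the variables $U$ and $T$ recording the energy $\kappa$ and the monopole number $\nu$.

An additive generator of $C_*$ is a critical point together with a homotopy class of paths to $\theta$. Its instanton grading $\deg_I$ is twice the energy of the path, and $\deg_I$ of a linear combination is the maximum over its terms. For an integer $i\geqslant 1$, take the infimum of $\deg_I(\alpha)$ over all $\alpha\in C_{2i-1}$ satisfying
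\begin{equation}\label{eq:special}
	d\alpha=0,\qquad \delta_1v^{j}(\alpha)=0\;\;\text{ for }0\leqslant j<i-1,\qquad \delta_1v^{i-1}(\alpha)\neq 0.
\end{equation}
The limit of this infimum, as the perturbation goes to zero, is a concordance invariant $\Gamma_K(i)\in(0,\infty]$. See \cite[Section 7]{DS1}, with the coefficient ring $R$ there equal to $\Z[T^{\pm1}]$.

The following computation builds on the description in \cite{DS1} of the instantons of two-bridge knots, and on the connected sum theorem for $\cS$-complexes proved there.

\begin{theorem}[{\cite[Sections 1 and 3]{DS2}}]\label{thm:74}
	Let $K$ be the connected sum of $N$ copies of $7_4$. Then $\Gamma_K(i)=3i/5$ for $1\leqslant i\leqslant N$.
\end{theorem}

\subsection{Reducible instantons on cobordisms}

Let $W$ be a smooth simply connected cobordism from $S^3$ to $S^3$ with $b^+(W)=0$. Let $S\subset W$ be a smoothly embedded, connected, oriented surface of genus $g$, forming a cobordism from the unknot to $K$. We also write $S$ for the Poincar\'e dual of its homology class. Each line bundle $L$ on $W$ determines a reducible singular instanton $A_L$ on $(W,S)$. Its energy, monopole number and index are as follows; see \cite[Section 2]{DS1} and \cite[Section 2]{DS2}:
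\begin{align}
	\kappa(A_L)&=-\left(c_1(L)+\tfrac14S\right)^2,\label{eq:kappa}\\
	\nu(A_L)&=2c_1(L)\cdot S+\tfrac12S\cdot S,\label{eq:nu}\\
	\ind(A_L)&=8\kappa(A_L)-2g+\tfrac12S\cdot S-\sigma(K)-1.\label{eq:ind}
\end{align}
Let $\kappa_{\min}$ be the least value of \eqref{eq:kappa}. The reducibles with this energy are called {\it minimal}, and they all have the same index. Their weighted count is
\[
	\eta(W,S)=\sum_{A_L\text{ minimal}}(-1)^{c_1(L)^2}\,T^{\nu(A_L)}\in\Z[T^{\pm1}].
\]

\begin{theorem}[{\cite[Section 4]{DS2}}]\label{thm:height}
	Let $(W,S)$ be as above. Suppose that the minimal reducibles have index $2i-1$ for some $i\geqslant 1$, and that $\eta(W,S)\neq0$. Then
	\[
		\Gamma_K(i)\leqslant 2\kappa_{\min}.
	\]
\end{theorem}

This is the inequality of \cite{DS2} for negative definite cobordisms of height $i$, in the case that the incoming knot is the unknot. The chain $\alpha$ in \eqref{eq:special} is obtained by counting isolated instantons on $(W,S)$, and $\delta_1v^{i-1}(\alpha)$ is computed from the links of the minimal reducibles.

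\subsection{Immersed surfaces}

By an {\it immersed surface} we will always mean a compact, connected, oriented surface which is smoothly and properly immersed, and whose only singularities are interior transverse double points. Its genus is that of the domain. For disks, the following is the bound on the clasp number in \cite[Theorem 1]{DS2}. We spell out the argument in order to keep track of the genus.

\begin{prop}\label{prop:trade}
	Suppose that the connected sum of $N$ copies of $7_4$ bounds an immersed surface in the 4-ball of genus $g$, with $s$ positive double points and any number of negative double points. Then
	\[
		s\geqslant \tfrac65\,(N-g).
	\]
\end{prop}

\begin{proof}
	Write $K$ for the knot, so that $\sigma(K)=-2N$. We may assume that $i:=N-g\geqslant1$. Remove a small ball centered at an embedded point of the surface, and blow up every double point by a connected sum with $\overline{{\bf CP}}{}^2$. The result is a pair $(W,S)$ as in the previous subsection, with $S$ of genus $g$. A positive double point contributes twice an exceptional class to the homology class of $S$, and a negative one contributes zero. We may thus order and orient the exceptional classes $E_j$ so that
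	\[
		S=2(E_1+\cdots+E_s),\hspace{1cm} S\cdot S=-4s.
	\]
	If $c_1(L)=\sum_j l_jE_j$, then \eqref{eq:kappa} and \eqref{eq:nu} become
	\[
		\kappa(A_L)=\sum_{j\leqslant s}\left(l_j+\tfrac12\right)^2+\sum_{j>s}l_j^2,\hspace{1cm}
		\nu(A_L)=-2\sum_{j\leqslant s}(2l_j+1).
	\]
	Therefore $\kappa_{\min}=s/4$, and $A_L$ is minimal exactly when $l_j\in\{0,-1\}$ for $j\leqslant s$ and $l_j=0$ for $j>s$. It follows that $\eta(W,S)=(T^{-2}-T^2)^s\neq0$. By \eqref{eq:ind}, the minimal reducibles have index
	\[
		2s-2g-2s+2N-1=2i-1.
	\]
	Since $1\leqslant i\leqslant N$, Theorems \ref{thm:74} and \ref{thm:height} give $3i/5=\Gamma_K(i)\leqslant s/2$.
\end{proof}

\section{Linear plumbings}\label{sec:plumb}

This section collects some standard facts about two-bridge knots, viewed as the boundaries of plumbed surfaces. General references are \cite[Chapter 12]{BZ} and \cite{HT}.

\subsection{Seifert forms}\label{subsec:seifert}

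For $c\in\Z$, let $H_c\subset S^3$ be the unknotted oriented annulus whose boundary circles, with the boundary orientation, have linking number $c$. Thus $H_1$ is the positive Hopf band. Given $\bc=(c_1,\ldots,c_m)$ with $m$ even, let $F(\bc)$ be a surface obtained by plumbing $H_{c_{i+1}}$ to $H_{c_i}$ for each $1\leqslant i<m$. It has genus $m/2$, and its boundary $K(\bc)$ is the two-bridge knot (possibly trivial) associated to the continued fraction
\begin{equation}\label{eq:cf}
	2c_1-\cfrac{1}{2c_2-\cfrac{1}{\ddots-\cfrac{1}{2c_m}}}.
\end{equation}
The knot $K(\bc)$ is invertible, it is unchanged by reversing the order of $\bc$, and $-K(\bc)=K(-\bc)$. Its four-plat diagram has $2\sum|c_i|$ crossings. For example, $K(1,1)$ is the right-handed trefoil, $K(2,2)=7_4$ and $K(1,4)=9_2$.

Let $\vartheta$ be the Seifert form of $F(\bc)$. The cores $z_1,\ldots,z_m$ of the annuli are a basis of the first homology, and
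\[
	\vartheta(z_i,z_i)=-c_i,\hspace{1cm}\vartheta(z_i,z_j)=0\;\;\text{ if }|i-j|\geqslant2.
\]
One of $\vartheta(z_i,z_{i+1})$ and $\vartheta(z_{i+1},z_i)$ is $\pm1$, and the other is zero. Which of them vanishes depends on the side of $H_{c_i}$ to which $H_{c_{i+1}}$ is plumbed. Replacing a plumbing square by its complement in the plumbing sphere changes this side, and does not change the boundary \cite{HT}. {\it We are therefore free to prescribe, for each $i$, which of the two entries vanishes.} The sign of the other entry can be prescribed by orienting the cores one after another.

\begin{lemma}\label{lem:sig}
	Suppose that no $c_i$ is zero. Then $K(\bc)$ has Seifert genus $m/2$, the leading coefficient of its Alexander polynomial is $\pm c_1\cdots c_m$, and
	\[
		\sigma(K(\bc))=-\sum_{i=1}^m\sgn(c_i).
	\]
\end{lemma}

\begin{proof}
	We may take the Seifert matrix to be triangular. Its determinant is then $c_1\cdots c_m\neq0$, which gives the first two claims. The symmetrized matrix is tridiagonal, with $-2c_i$ on the diagonal and $\pm1$ next to it. It is congruent over $\Q$ to the diagonal matrix with entries $d_1=-2c_1$ and $d_i=-2c_i-1/d_{i-1}$. By induction, $|d_i|>1$ and $d_i$ has the sign of $-c_i$.
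\end{proof}

\subsection{Cobordisms}

Cobordisms between knots are taken in $[0,1]\times S^3$. Genus and the number of positive double points are both additive under composition and under connected sum of immersed cobordisms.

\begin{lemma}\label{lem:moves}
	Let $\bc$ be a sequence of even length.
	\begin{itemize}
		\item[\emph{(i)}] Suppose $\bc'$ is obtained from $\bc$ by adding $1$ to an entry (resp.\ subtracting $1$ from an entry). Then there is an immersed annulus from $K(\bc)$ to $K(\bc')$ with a single double point, which is positive (resp.\ negative).
		\item[\emph{(ii)}] $K(\ldots,x,0,y,\ldots)=K(\ldots,x+y,\ldots)$.
		\item[\emph{(iii)}] Delete $2r$ entries from $\bc$, and let $\bc_1,\ldots,\bc_l$ be the maximal blocks of consecutive entries which remain. If each block has even length, then there is a smoothly embedded cobordism of genus $r$ between $K(\bc)$ and $K(\bc_1)\#\cdots\#K(\bc_l)$.
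	\end{itemize}
\end{lemma}

\begin{proof}
	Adding a full twist to $H_c$ to obtain $H_{c+1}$ changes a negative crossing of the boundary into a positive one, after a Reidemeister II move if necessary. The trace of this crossing change has one positive double point, and the trace of the opposite change has one negative double point. This proves (i). Part (ii) holds because the substitution does not change the value of \eqref{eq:cf}.

	For (iii), cut each of the $2r$ annuli being deleted along a cocore arc which misses the plumbing squares. This turns each of them into a disk. Plumbing two surfaces to disjoint squares in such a disk produces their boundary connected sum. We thus obtain a subsurface $F'\subset F(\bc)$ which is a boundary connected sum of the $F(\bc_j)$. After shrinking $F'$ into the interior of $F(\bc)$, the closure of its complement is a connected surface with two boundary components and Euler characteristic $-2r$. Push this surface into $[0,1]\times S^3$.
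\end{proof}

\section{Locally flat surfaces}\label{sec:top}

In this section we bound the topological slice genus of a plumbing whose two halves have opposite Seifert forms over $\Q$. The bound does not depend on the length of the plumbing.

\subsection{Alexander-trivial subgroups}

Knots with trivial Alexander polynomial are topologically slice, by Freedman's theorem \cite{FQ}. We use the following consequence.

\begin{theorem}[\cite{BFLL,FL}]\label{thm:freedman}
	Let $F$ be a Seifert surface of genus $g$ for a knot $K$, with Seifert form $\vartheta$. Let $M$ be the matrix of $\vartheta$ on a list of $2r$ classes in $H_1(F;\Z)$. If $\det(tM-M^\intercal)$ is a unit in $\Z[t^{\pm1}]$, then $\gtop(K)\leqslant g-r$.
\end{theorem}

Setting $t=1$ shows that such classes are automatically a basis for a summand of $H_1(F;\Z)$. This summand is called {\it Alexander-trivial}.

\subsection{Opposite sequences}

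\begin{definition}\label{def:opp}
	Two sequences of integers $\bp=(p_1,\ldots,p_m)$ and $\bq=(q_1,\ldots,q_m)$ are {\it opposite} if
	\[
		4p_i+q_i=0\;\;\text{ for $i$ odd},\hspace{1cm} p_i+4q_i=0\;\;\text{ for $i$ even}.\quad\diamond
	\]
\end{definition}

\begin{prop}\label{prop:top}
	Let $\bp$ and $\bq$ be opposite sequences of length $m$.
	\begin{itemize}
		\item[\emph{(i)}] For any sequence $\bw$ of length $2a\geqslant2$, we have
		\[
			\gtop\big(K(q_m,\ldots,q_1,\bw,p_1,\ldots,p_m)\big)\leqslant a.
		\]
		\item[\emph{(ii)}] If $m$ is even, then $\gtop(K(\bp)\#K(\bq))\leqslant1$.
	\end{itemize}
\end{prop}

\begin{proof}
	Consider (i). The plumbing has genus $m+a$. For $1\leqslant i\leqslant m$, let $e_i$ and $f_i$ be the cores of the annuli labelled by $p_i$ and $q_i$, respectively. Let $e_0$ and $f_0$ be the cores of the last and first annuli of $\bw$. These are distinct, and are adjacent to $e_1$ and $f_1$, respectively. As explained in Subsection \ref{subsec:seifert}, we may choose the plumbing and the orientations so that for $1\leqslant i\leqslant m$ we have
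	\begin{align*}
		\vartheta(e_i,e_i)&=-p_i, & \vartheta(e_i,e_{i-1})&=1, & \vartheta(e_{i-1},e_i)&=0,\\
		\vartheta(f_i,f_i)&=-q_i, & \vartheta(f_i,f_{i-1})&=-1, & \vartheta(f_{i-1},f_i)&=0.
	\end{align*}
	The classes $e_i$ and $f_j$ pair to zero in both orders unless $i=j=0$. Any two classes whose indices differ by at least two also pair to zero. For $1\leqslant i\leqslant m$, define
	\[
		x_i=\begin{cases}2e_i+f_i& i\text{ odd}\\ e_i+2f_i& i\text{ even}\end{cases}
		\hspace{1.5cm}
		y_i=\begin{cases}f_{i-1}& i\text{ odd}\\ e_{i-1}& i\text{ even}\end{cases}
	\]

	We first check that $\vartheta$ vanishes on the span of the $x_i$. The equation $\vartheta(x_i,x_i)=0$ is the condition in Definition \ref{def:opp}. For $i\geqslant 2$ we have
	\[
		\vartheta(x_i,x_{i-1})=2\,\vartheta(e_i,e_{i-1})+2\,\vartheta(f_i,f_{i-1})=0,\hspace{1cm}\vartheta(x_{i-1},x_i)=0,
	\]
	and the remaining pairings vanish because the indices differ by at least two.

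	Next, define $m\times m$ matrices by $X_{ij}=\vartheta(x_i,y_j)$ and $Y_{ij}=\vartheta(y_j,x_i)$. If $i>j$, then $x_i$ involves only classes of index at least $j+1$, while $y_j$ has index $j-1$. Hence $X$ and $Y$ are upper triangular. On the diagonal, $Y_{ii}=0$, while $X_{ii}=\vartheta(f_i,f_{i-1})=-1$ for $i$ odd and $X_{ii}=\vartheta(e_i,e_{i-1})=1$ for $i$ even. The matrix $M$ of $\vartheta$ on $x_1,\ldots,x_m,y_1,\ldots,y_m$ satisfies
	\[
		tM-M^\intercal=\begin{bmatrix}0& tX-Y\\ tY^\intercal-X^\intercal&\ast\end{bmatrix}.
	\]
	The two off-diagonal blocks are triangular, with diagonal entries $\pm t$ and $\pm1$, respectively. Thus $\det(tM-M^\intercal)=\pm t^m$, and Theorem \ref{thm:freedman} gives the bound $(m+a)-m=a$.

	For (ii), use the boundary connected sum of $F(\bp)$ and $F(\bq)$, which has genus $m$. There are now no classes $e_0$ and $f_0$, but the same computation applies to the $2(m-1)$ classes $x_i,y_i$ with $2\leqslant i\leqslant m$.
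\end{proof}

\begin{remark}
	The coefficients in the definition of $x_i$ matter. Each $x_i$ has coefficient $1$ on one of the two sides, and this is what makes the diagonal entries of $X$ units. The other coefficient is responsible for the factor of $4$ in Definition \ref{def:opp}, which allows an entry $-1$ in $\bq$ to sit opposite an entry $4$ in $\bp$. $\diamond$
\end{remark}

\section{Computations}\label{sec:comp}

From now on $p_i$ and $q_i$ are the periodic sequences \eqref{eq:pq}. For odd $i$ the pair $(p_i,q_i)$ is $(-3,12)$ or $(2,-8)$, and for even $i$ it is $(4,-1)$ or $(-8,2)$. The initial segments of any given length are therefore opposite. We first bound the smooth slice genus of the associated knots, and then prove the theorems of the introduction.

\subsection{Cobordisms to connected sums of $7_4$}

Recall that $P_n=K(p_1,\ldots,p_{6n})$ and $-Q_n=K(q_1,\ldots,q_{6n})$.

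\begin{prop}\label{prop:cobs}
	Let $n\geqslant1$.
	\begin{itemize}
		\item[\emph{(i)}] There is an immersed cobordism from $P_n$ to the connected sum of $2n$ copies of $7_4$ which has genus $n$ and no positive double points.
		\item[\emph{(ii)}] There is an immersed cobordism from $-Q_n$ to the connected sum of $n$ copies of $7_4$ which has genus $n$ and exactly $n$ positive double points.
	\end{itemize}
\end{prop}

\begin{proof}
	Note first that $K(4,2)=K(2,4)$, and that by Lemma \ref{lem:moves}(i) there is an immersed annulus from this knot to $K(2,2)=7_4$ whose two double points are negative.

	For (i), delete the entries $-3$ and $-8$ from each period $(-3,4,2,-8,2,4)$. This removes $2n$ entries, and leaves $2n$ blocks, each equal to $(4,2)$ or $(2,4)$. Lemma \ref{lem:moves}(iii) gives an embedded cobordism of genus $n$ from $P_n$ to the connected sum of $2n$ copies of $K(4,2)$. Compose it with the above annuli.

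	For (ii), add $1$ to the second entry of each period. By Lemma \ref{lem:moves}(i), this is realized by an immersed annulus with $n$ positive double points. Lemma \ref{lem:moves}(ii) then shortens each period:
	\[
		(12,-1,-8,2,-8,-1)\;\longrightarrow\;(12,0,-8,2,-8,-1)\;\longrightarrow\;(4,2,-8,-1).
	\]
	Now delete the entries $-8$ and $-1$ from each of the $n$ shortened periods. This removes $2n$ entries and leaves $n$ blocks equal to $(4,2)$. We conclude as in (i).
\end{proof}

\begin{prop}\label{prop:smooth}
	For all $n,r\geqslant1$ we have $g_4\big(r(P_n\#-Q_n)\big)\geqslant rn/6$.
\end{prop}

\begin{proof}
	Suppose that $r(P_n\#-Q_n)$ bounds a smooth surface of genus $g$ in the 4-ball. Attach to it the connected sum of $r$ copies of each of the two cobordisms in Proposition \ref{prop:cobs}. We obtain an immersed surface of genus $g+2rn$, with $rn$ positive double points, whose boundary is the connected sum of $3rn$ copies of $7_4$. By Proposition \ref{prop:trade},
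	\[
		rn\geqslant\tfrac65\big(3rn-(g+2rn)\big)=\tfrac65(rn-g),
	\]
	which rearranges to $g\geqslant rn/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:distance}]
	The two genus bounds are Proposition \ref{prop:top}(ii) and Proposition \ref{prop:smooth}. Choose upper triangular Seifert matrices $V$ and $V'$ for $P_n$ and $Q_n$, with all entries just above the diagonal equal to $1$. Their diagonal entries are $-p_i$ and $q_i$, respectively. Definition \ref{def:opp} says that
	\[
		V'=DVD,\hspace{1cm}D={\rm diag}\left(2,\tfrac12,\ldots,2,\tfrac12\right).
	\]
	As $\det D=1$, the two knots have the same Alexander polynomial and Levine--Tristram signatures. The knot Floer homology of an alternating knot is determined by its Alexander polynomial and signature \cite{OS-alt}.
\end{proof}

\subsection{Realizing all pairs of genera}

Fix $a\geqslant1$ and a sequence $\bw=(w_1,\ldots,w_{2a})$ of positive integers. For $m\geqslant0$, define the two-bridge knot
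\[
	J_m=J_m(\bw)=K(q_m,\ldots,q_1,\bw,p_1,\ldots,p_m).
\]

\begin{prop}\label{prop:family}
	The knots $J_m$ satisfy the following, for all $m\geqslant0$ and $n,r\geqslant1$.
	\begin{itemize}
		\item[\emph{(i)}] $\gtop(rJ_m)=ra$.
		\item[\emph{(ii)}] $g_4(J_0)=a$, and $|g_4(J_{m+1})-g_4(J_m)|\leqslant1$.
		\item[\emph{(iii)}] $g_4(rJ_{6n})\geqslant r(n/6-a)$.
	\end{itemize}
\end{prop}

\begin{proof}
	The entries $p_i$ and $q_i$ are non-zero and have opposite signs, so $\sigma(J_m)=-2a$ by Lemma \ref{lem:sig}. Hence $\gtop(rJ_m)\geqslant ra$ by \eqref{eq:murasugi}. The reverse inequality follows from Proposition \ref{prop:top}(i) and the subadditivity of $\gtop$. This proves (i).

	The knot $J_0=K(\bw)$ has Seifert genus $a$ and signature $-2a$, so $g_4(J_0)=a$. The sequence for $J_m$ is obtained from that for $J_{m+1}$ by deleting the first and last entries. By Lemma \ref{lem:moves}(iii), the two knots are related by a smooth cobordism of genus one. This proves (ii).

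	Finally, delete the $2a$ entries of $\bw$ from the sequence for $J_{6n}$. Lemma \ref{lem:moves}(iii) gives a smooth cobordism of genus $a$ between $J_{6n}$ and $P_n\#-Q_n$. Therefore
	\[
		g_4(rJ_{6n})\geqslant g_4\big(r(P_n\#-Q_n)\big)-ra,
	\]
	and (iii) follows from Proposition \ref{prop:smooth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
	We have $K_n=J_{6n}(1,1)$, so the statements about slice genera are parts (i) and (iii) of Proposition \ref{prop:family} with $a=1$. The defining sequence has length $12n+2$, and Lemma \ref{lem:sig} gives the Seifert genus. The absolute values of the $p_i$ and of the $q_i$ sum to $23$ and $32$ over one period. Thus the four-plat diagram has $2(55n+2)$ crossings.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
	Let $1\leqslant a\leqslant b$, and choose any sequence $\bw$ of $2a$ positive integers. By Proposition \ref{prop:family}, the sequence of integers $g_4(J_m(\bw))$ begins at $a$, changes by at most one at each step, and is unbounded. It therefore takes the value $b$ at some $m$, and for this $m$ we also have $\gtop(J_m(\bw))=a$. By Lemma \ref{lem:sig}, the leading coefficient of the Alexander polynomial of this knot has absolute value at least $w_1$. Letting $w_1$ go to infinity produces infinitely many distinct examples.
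\end{proof}

\end{document}
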